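\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\Y}{\mathcal Y}
\newcommand{\V}{\mathrm V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{clm}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Set-theoretic equations of rational singularities]
{Rational surface singularities as set-theoretic complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A surface germ in $\C^N$ is a set-theoretic complete intersection if it is the zero set of $N-2$ holomorphic functions. It is an open problem whether all normal surface singularities have this property. We prove the following for the rational ones.

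If $(X,o)$ is a rational surface singularity and $N$ is sufficiently large, then every embedding of $(X,o)$ in $\C^N$ is a set-theoretic complete intersection. The same holds for the quotient of any complete intersection surface singularity by a finite abelian group acting freely off the origin. For rational singularities with reduced fundamental cycle, no restriction on $N$ is needed.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,o)\subset(\C^N,o)$ be a reduced analytic germ of pure dimension $d$. At least $N-d$ holomorphic functions are needed to define $X$ as a set, and $X$ is called a \emph{set-theoretic complete intersection} if this number suffices. The study of the least number of equations goes back to Kronecker \cite{Kr}; see \cite{Ly} for a survey. The link of a set-theoretic complete intersection is $(d-2)$-connected \cite{Ham}, which excludes many germs of dimension $d\ge3$. For $d=2$ this is Hartshorne's connectedness condition \cite{Har}, and every normal germ satisfies it. One therefore asks whether every normal surface singularity is a set-theoretic complete intersection, at least in some embedding. Rational singularities are the first class to test. A rational singularity of multiplicity $m$ has embedding dimension $m+1$ and its ideal needs $\binom m2$ generators (\cite{Ar}, \cite{Wa}), so it is a complete intersection only if $m\le2$.

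The positive results in the literature concern varieties whose equations have a special form. Verdi \cite{Ve} treated rational normal curves, and hence the cones over them; for scrolls see Robbiano and Valla \cite{RV} and B\u adescu and Valla \cite{BV}. Certain determinantal ideals and reducible varieties of minimal degree were treated by Valla \cite{Va} and Barile \cite{Ba}. Barile, Morales and Thoma \cite{BMT} showed that simplicial toric varieties with full parametrization are set-theoretic complete intersections in positive characteristic, and need at most one more equation in characteristic zero. In positive characteristic one can use the Frobenius map, as in the theorem of Cowsik and Nori on curves \cite{CN}. For characteristic zero, see the preprint \cite{As} on formal curves, and \cite{Dj} for the present state of the homogeneous problem for smooth rational quartics. None of these works applies to a general rational surface singularity.

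We call $(X,o)$ a \emph{stable set-theoretic complete intersection} if it is a set-theoretic complete intersection in some $\C^{N_0}$. Two embeddings of a germ in the same smooth germ differ by an automorphism of the latter. Hence every embedding in $\C^N$ with $N\ge N_0$ is then a set-theoretic complete intersection. Our first result is the following (see Theorem~\ref{t:quotient}).

\begin{thm}\label{t:A}
Let a finite abelian group $G$ act on a complete intersection surface singularity $(Y,o)$, freely on $Y\setminus\{o\}$. Then $Y/G$ is a stable set-theoretic complete intersection.
\end{thm}

Okuma \cite{Ok} proved that the universal abelian cover of a rational singularity is a complete intersection. This and related results give the next theorem.

\begin{thm}\label{t:B}
Every rational surface singularity is a stable set-theoretic complete intersection. So is every splice-quotient singularity, and every minimally elliptic or quasihomogeneous normal surface singularity whose link is a $\mathbb Q$-homology sphere.
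\end{thm}

The proof adds many variables, and we do not know whether $N_0$ can always be taken to be the embedding dimension. We prove that it can under a condition on the resolution graph (Theorem~\ref{t:minimal}). In particular, we obtain the following result, which includes all cyclic quotient surface singularities.

\begin{thm}\label{t:C}
A rational surface singularity with reduced fundamental cycle is a set-theoretic complete intersection in every embedding.
\end{thm}

The difficulty in Theorem~\ref{t:A} is as follows. If $Y\subset\C^n$, then $Y/G$ is cut out by $n-2$ equations in $\C^n/G$, but $\C^n/G$ is in general not a set-theoretic complete intersection. We treat one cyclic factor $H$ of $G$ at a time, and transfer its action from $\C^n$ to the three-dimensional quadric cone $Q$. Off the vertex, $Q/H$ is a fiber product of two cones over scrolls. This description uses one equation too many, and we merge the surplus with one of the equations of the surface.

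In Section~\ref{s:pre} we prove four lemmas which change a system of equations without changing its zero set. In Section~\ref{s:models} we introduce models over $Q$ and remove from them all other coordinates on which $H$ acts. Section~\ref{s:cone} deals with the quotient of $Q$. The theorems above are proved in the last section.

\section{Preliminaries}\label{s:pre}

All spaces are reduced complex analytic germs at the origin, and $\cO_S$ denotes the local ring of $S$. We write $\V(f_1,\dots,f_k)$ for the common zero set of the $f_i$, and use the Nullstellensatz freely.

Let $G$ be a finite abelian group of order $e$, and let $\hat G$ be its character group, written additively. If $G$ acts on $S$, the eigenspace decomposition is a $\hat G$-grading of $\cO_S$. The words \emph{homogeneous} and \emph{degree} refer to this grading, and \emph{invariant} means of degree $0$. The $e$-th power of a homogeneous function is invariant. If a homogeneous function lies in an ideal with homogeneous generators, the coefficients can be chosen homogeneous of the appropriate degrees. A homogeneous function on a $G$-stable subgerm extends to a function of the same degree. We always make such choices. All actions on $\C^n$ are diagonal, so the coordinates are homogeneous.

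\begin{defn}
A surface germ $Y$ with an action of $G$ is \emph{$G$-admissible} if, for some $n$, it is equivariantly isomorphic to the zero set of $n-2$ homogeneous functions on $\C^n$.
\end{defn}

For trivial $G$ this says that $Y$ is a stable set-theoretic complete intersection. A complete intersection surface germ with an action of $G$ is $G$-admissible. To see this, embed it by homogeneous generators of its maximal ideal, and take homogeneous minimal generators of the defining ideal.

The first lemma is Kronecker's classical argument.

\begin{lem}\label{l:kron}
Let $f_0,\dots,f_n\in\cO_{\C^n}$ vanish at the origin. There are constants $c_i$ such that $f_0$ vanishes on $\V(f_1+c_1f_0,\dots,f_n+c_nf_0)$.
\end{lem}

\begin{proof}
Choose the $c_i$ successively so that each irreducible component of $\V(f_1+c_1f_0,\dots,f_i+c_if_0)$ on which $f_0\not\equiv0$ has dimension at most $n-i$. Each such component at stage $i-1$ excludes at most one value of $c_i$. At stage $n$ there are no such components, because $f_0(o)=0$.
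\end{proof}

In the rest of this section $S$ is a germ with an action of $G$, and all given functions are homogeneous elements of $\cO_S$. The next lemma saves an equation by means of a syzygy. It is a variant of a familiar device (cf.\ \cite{SV}, \cite{Ba}).

\begin{lem}\label{l:syz}
Suppose that $a_1f_1=a_2f_2$ and $\theta\in\sqrt{(a_1,a_2)}$. Then $\V(f_1,f_2,\theta)$ is the zero set of two invariant functions.
\end{lem}

\begin{proof}
After taking $e$-th powers, all five functions are invariant. Write $\theta^k=a_1p_1-a_2p_2$. Then
\[
a_1(f_1+\theta p_1)-a_2(f_2+\theta p_2)=\theta^{k+1},
\]
so the two functions $f_i+\theta p_i$ have the required zero set.
\end{proof}

\begin{lem}\label{l:exch}
Let $\fc\subset\cO_S$ be a homogeneous ideal. Suppose that $\theta\in\sqrt\fc$ and $f_j-\bar f_j\in\sqrt\fc$ for $1\le j\le m$. Then there are invariant functions $\theta',c_1,\dots,c_m\in\fc$ and positive multiples $k_j$ of $e$ such that
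\[
\V(\theta,f_1,\dots,f_m)=\V(\theta',\bar f_1^{k_1}+c_1,\dots,\bar f_m^{k_m}+c_m).
\]
\end{lem}

\begin{proof}
We can treat the $f_j$ one after another, so let $m=1$ and drop the index. After taking powers, $\theta$, $f$ and $\bar f$ are invariant and $\theta\in\fc$. Write $\bar f^k=af+c$ with $c\in\fc$, and put
\[
f'=\theta+af=\bar f^k+(\theta-c).
\]
Then $\V(\theta,f)=\V(f',f)$. Since $f\in\sqrt{(f')+\fc}$, we can write $f^l=a'f'+\theta'$ with $\theta'\in\fc$. Thus $\V(f',f)=\V(f',\theta')$.
\end{proof}

Taking powers cannot turn an invariant equation into one of nonzero degree. This becomes possible when variables are added.

\begin{lem}\label{l:root}
Let $z_1,\dots,z_m$ have the same degree $\beta$, let $\theta\in\sqrt{(z_1,\dots,z_m)}$ vanish at the origin, and let $\psi\in\hat G$. Then there are a space $\C^l$ with coordinates $q_1,\dots,q_l$, each of degree $0$ or $\psi$, and functions $h_1,\dots,h_l,z$ on $S\times\C^l$ with the following properties:
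\begin{enumerate}
\item $\V(h_1,\dots,h_l,z)=\V(\theta)\times\{0\}$;
\item the $h_i$ are invariant and $z$ has degree $\beta+\psi$;
\item $z$ is a linear combination of the $z_i$ with coefficients in $\C[q_1,\dots,q_l]$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\theta$ is invariant. Write $\theta^k=\sum z_i^ep_i$ with invariant $p_i$. Multiplying by $\theta$, we may assume that $p_i\in(\theta)$. We use induction on $m$.

If $m=1$, take $q_1$ of degree $\psi$, and put $h_1=q_1^e-p_1$ and $z=q_1z_1$. On $\V(h_1)$ we have $z^e=\theta^k$, and $\theta=0$ implies $q_1=0$. This gives (1).

If $m\ge2$, take $q_1,q_2$ of degree $0$, and put $h_1=q_1^e-p_1$ and $h_2=q_2^e+p_2$. The zero set of $\theta$ on $S'=\V(h_1,h_2)\subset S\times\C^2$ is $\V(\theta)\times\{0\}$. On $S'$ the function
\[
z_1^ep_1+z_2^ep_2=(q_1z_1)^e-(q_2z_2)^e
\]
is divisible by $q_1z_1-q_2z_2$. Hence the inductive hypothesis applies to $S'$ and the $m-1$ functions $q_1z_1-q_2z_2,z_3,\dots,z_m$.
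\end{proof}

\section{Models over the quadric cone}\label{s:models}

In this section and the next we assume that $G=H\times G'$, where $H$ is cyclic of order $r\ge2$. We fix $\chi\in\hat G$ which is faithful on $H$ and trivial on $G'$. Let $Y$ be a $G$-admissible surface germ satisfying the following condition.

\begin{cond}\label{c:square}
There are $s_1,s_2,s\in\cO_Y$ of degree $\chi$ such that $s_1s_2=s^2$ and $H$ fixes every point of $\V(s_1,s_2)$.
\end{cond}

Let
\[
Q=\{w=(w_{ij})\in\C^4\mid w_{11}w_{22}=w_{12}w_{21}\},
\]
where each $w_{ij}$ has degree $\chi$. We denote by $\fw$ the ideal of $\cO_{Q\times\C^n}$ generated by the $w_{ij}$. A coordinate of $\C^n$ is called \emph{moving} if it is not fixed by $H$.

\begin{defn}
A \emph{model} is a $G$-stable subgerm $\Y\subset Q\times\C^n$ such that:
\begin{enumerate}
\item[(M1)] $\Y$ is the zero set of $n+1$ homogeneous functions on $Q\times\C^n$;
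\item[(M2)] $\Y/H$ is $G'$-equivariantly isomorphic to $Y/H$, and the non-moving coordinates of $\C^n$ generate the maximal ideal of $\cO_\Y^H$;
\item[(M3)] the moving coordinates vanish on $\Y\cap\{w=0\}$.
\end{enumerate}
\end{defn}

\begin{lem}\label{l:exist}
A model exists.
\end{lem}

\begin{proof}
Let $Y\subset\C^n$ be defined by $n-2$ homogeneous functions. Passing to a graph, we may assume that the coordinates include homogeneous generators of the maximal ideal of $\cO_Y^H$. Let $\Y$ be the graph of the map
\[
\begin{pmatrix}s_1&s\\ s&s_2\end{pmatrix}\colon Y\to Q .
\]
Then (M2) and (M3) hold. In $Q\times Y$ the graph is defined by the three equations
\[
w_{11}=s_1,\qquad w_{22}=s_2,\qquad w_{12}+w_{21}=2s.
\]
Indeed, they imply $w_{12}w_{21}=s^2$, and therefore $w_{12}=w_{21}=s$. This gives (M1).
\end{proof}

By \emph{enlarging} a model we mean adding non-moving coordinates and replacing $\Y$ by the graph of homogeneous functions, possibly zero, which vanish at the origin. The result is again a model. We keep the letters $\Y$ and $n$ for it.

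\begin{lem}\label{l:deep}
Let $\Y\subset Q\times\C^n$ be a model.
\begin{enumerate}
\item The $n+1$ equations of $\Y$ can be chosen invariant, with one of them in $\fw$.
\item Suppose that one of the equations, say $\theta$, lies in $\fw$, and let $\gamma\in\hat G$. After enlarging the model, we can replace $\theta$ by a function $z\in\fw$ of degree $\gamma$ which involves no moving coordinate. The other old equations are unchanged, and the added equations are invariant.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take invariant equations $f_0,\dots,f_n$. By Lemma~\ref{l:kron}, applied on $\{w=0\}=\C^n$, we may assume that $f_0^k\equiv\sum_{i\ge1}a_if_i\pmod\fw$ for some $k$. Replace $f_0$ by $f_0^k-\sum_{i\ge1} a_if_i$.

(2) Choose $k\ge1$ such that $\psi=\gamma-k\chi$ is trivial on $H$. Apply Lemma~\ref{l:root} to $\theta$ and the four functions $w_{ij}^k$.
\end{proof}

\begin{prop}\label{p:elim}
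There is a model without moving coordinates.
\end{prop}

\begin{proof}
Let $\Y$ be a model with a moving coordinate $b$, of degree $\beta$. It is enough to construct a model with one moving coordinate fewer.

\begin{clm}\label{clm:1}
After enlarging the model, one of the equations has the form $b^\nu-g$, where $g\in\fw$ has degree $\beta$ and does not involve $b$, and $\nu\equiv1\pmod e$.
\end{clm}

By Lemma~\ref{l:deep} we may assume that $\Y=\V(z',f_1,\dots,f_n)$, where $z'\in\fw$ has degree $\beta$ and the $f_i$ are invariant. Choose $k\ge1$ such that $\beta-k\chi$ is trivial on $H$, and put
\[
\fa=(w_{11}^k,w_{12}^k,w_{21}^k,w_{22}^k)\,\fw .
\]
The ideal $(f_1,\dots,f_n)+\fa$ defines $\Y\cap\{w=0\}$, so its radical contains $b$ by (M3). For large $\nu\equiv1\pmod e$ we therefore have $(z')^\nu\in\fa$ and $b^\nu\equiv\sum a_if_i\pmod\fa$, with $a_i$ of degree $\beta$. We replace $z'$ by
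\[
(z')^\nu+\sum a_if_i=b^\nu-\sum w_{ij}^k\tilde p_{ij},
\]
where the $\tilde p_{ij}\in\fw$ have degree $\beta-k\chi$. Now add four non-moving coordinates $p_{ij}$ of this degree, with equations $p_{ij}=\tilde p_{ij}$. Then Claim~\ref{clm:1} holds with $g=\sum w_{ij}^kp_{ij}$.

\begin{clm}\label{clm:2}
After a further enlargement, $\Y=\V(b^\nu-g,z,f_1,\dots,f_{n-1})$, where $z\in\fw$ has degree $-\beta$ and does not involve $b$, and the $f_i$ are invariant.
\end{clm}

Let $f_1,\dots,f_n$ now denote the equations other than $b^\nu-g$, made invariant by taking powers. By Lemma~\ref{l:kron}, applied on $\{w=0,\ b=0\}=\C^{n-1}$, we may assume that
\[
f_n\in\sqrt{(f_1,\dots,f_{n-1},b^\nu-g)+\fw}.
\]
Hence $f_n$ can be replaced by an invariant element of $\fw$. Claim~\ref{clm:2} follows from Lemma~\ref{l:deep}~(2) with $\gamma=-\beta$.

\smallskip
We can now remove $b$. Write $Q\times\C^n=S\times\C$, where $b$ is the last coordinate, and let $S'=\V(b^\nu-g)$. Put $y=g^{e-1}$. Then $y,z\in\cO_S$ both have degree $-\beta$. Consider the finite map
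\[
\varphi\colon S'\to S\times\C^2,\qquad (v_1,v_2)=(by,bz),
\]
over $S$. The new coordinates $v_1,v_2$ are invariant. The image $S''$ of $\varphi$ is the zero set of
\[
E=zv_1-yv_2,\qquad N_1=v_1^\nu-gy^\nu,\qquad N_2=v_2^\nu-gz^\nu .
\]
Indeed, at a zero of these functions with $(y,z)\ne(0,0)$ we have $(v_1,v_2)=b(y,z)$ for some $b$ with $b^\nu=g$. At a zero with $y=z=0$ we have $g=v_1=v_2=0$.

We regard $\cO_{S''}$ as a subring of $\cO_{S'}$. The $\cO_S$-module $\cO_{S'}$ is generated by $1,b,\dots,b^{\nu-1}$, so $(y,z)^{\nu-1}\cO_{S'}\subset\cO_{S''}$. Consequently
\[
\fc:=(y,z)^\nu\cO_{S'}\subset(y,z)\cO_{S''}.
\]
The radical of $\fc$ in $\cO_{S'}$ contains $z$. It also contains $b$, since $b^{\nu(e-1)}=y$. We apply Lemma~\ref{l:exch} on $S'$ with $\theta=z$ and $\bar f_j=f_j|_{b=0}\in\cO_S$. It shows that $\Y$ is defined in $S'$ by invariant functions
\[
\theta'\in(y,z)\cO_{S''},\qquad f_1',\dots,f_{n-1}'\in\cO_{S''}.
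\]
Extend them to $S\times\C^2$, keeping $\theta'$ in the ideal $(y,z)$. Then
\[
\varphi(\Y)=\V(E,N_1,N_2,\theta',f_1',\dots,f'_{n-1}).
\]
On $\V(E)$ we have $z^\nu N_1=y^\nu N_2$. By Lemma~\ref{l:syz}, the three functions $N_1,N_2,\theta'$ can be replaced there by two. Thus $\varphi(\Y)$ is defined by $n+2$ homogeneous functions in $S\times\C^2=Q\times\C^{n+1}$, which is (M1).

The ring $\cO_{\varphi(\Y)}$ is an analytic subalgebra of $\cO_\Y$ containing all the non-moving coordinates. By (M2) for $\Y$ it contains $\cO_\Y^H$, so the two rings have the same $H$-invariants. Hence (M2) holds for $\varphi(\Y)$, and (M3) is inherited from $\Y$. The moving coordinates of $\varphi(\Y)$ are those of $\Y$ other than $b$.
\end{proof}

\section{The quotient of the quadric cone}\label{s:cone}

We keep the assumptions of the preceding section. Our aim is the following.

\begin{thm}\label{t:cyclic}
If $Y$ is $G$-admissible and satisfies Condition~\ref{c:square}, then $Y/H$ is $G'$-admissible.
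\end{thm}

We define two finite maps $u,u'\colon Q\to\C^{2r+2}$, from the rows and from the columns of $w$, by
\[
u_{ik}=w_{i1}^{r-k}w_{i2}^k,\qquad u'_{jk}=w_{1j}^{r-k}w_{2j}^k\qquad(i,j\in\{1,2\},\ 0\le k\le r).
\]
Their components are invariant. The two maps have the same image $\Sigma$, the cone over a rational normal scroll. The next lemma is known (\cite{Ve}, \cite{RV}, \cite{BV}), and we recall its short proof.

\begin{lem}\label{l:scroll}
The cone $\Sigma\subset\C^{2r+2}$ is the zero set of $2r-1$ polynomials.
\end{lem}

\begin{proof}
Let $C_k\subset\C^{k+1}$ be the set of points $(\xi^k,\xi^{k-1}\eta,\dots,\eta^k)$, and put
\[
F_k=\sum_{j=0}^k(-1)^j\binom kj\,x_j\,x_k^j\,x_{k+1}^{k-j}.
\]
Let $(x_0,\dots,x_k)\in C_k$. If $x_0\ne0$, then $x_j=x_0\lambda^j$ for some $\lambda$, and $F_k=x_0(x_{k+1}-\lambda x_k)^k$. If $x_0=0$, then $F_k=\pm x_k^{k+1}$. Hence $F_k$ defines $C_{k+1}$ in $C_k\times\C$, and $F_1,\dots,F_{r-1}$ define $C_r$. On $C_r\times C_r$, with $u_{ik}=w_{i1}^{r-k}w_{i2}^k$ for an arbitrary matrix $w$, we have
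\[
\sum_{k=0}^r(-1)^k\binom rk u_{1k}\,u_{2,r-k}=(\det w)^r .
\]
This polynomial therefore defines $\Sigma$ in $C_r\times C_r$.
\end{proof}

On $\Sigma\times\Sigma$, with coordinates $(u,u')$, consider the matrices
\[
W=\begin{pmatrix}u_{10}&u_{1r}\\ u_{20}&u_{2r}\end{pmatrix},\qquad
W'=\begin{pmatrix}u'_{10}&u'_{20}\\ u'_{1r}&u'_{2r}\end{pmatrix}.
\]
At a point $(u(w),u'(w'))$ their entries are $w_{ij}^r$ and $(w'_{ij})^r$. In particular
\begin{equation}\label{eq:det}
\det W=\det W'=0\quad\text{on }\Sigma\times\Sigma .
\end{equation}
Let $U\subset\Sigma\times\Sigma$ be the image of the map $\Phi=(u,u')\colon Q\to\Sigma\times\Sigma$.

\begin{lem}\label{l:U}
\begin{enumerate}
\item $U$ is defined in $\Sigma\times\Sigma$ by $W=W'$.
\item If $H$ acts trivially on $\C^n$, then the subring $\cO_{U\times\C^n}$ of $\cO_{Q\times\C^n}$ contains every $H$-invariant element of $\fw^{2r}$.
\end{enumerate}
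\end{lem}

\begin{proof}
(1) Clearly $W=W'$ on $U$. Conversely, let $w,w'\in Q$ be nonzero with $w_{ij}^r=(w'_{ij})^r$. Write $w_{ij}=\xi_i\eta_j$ and $w'_{ij}=\xi'_i\eta'_j$. After rescaling $\xi'$ and $\eta'$ by inverse factors, we have $\xi_i'=\zeta_i\xi_i$ and $\eta_j'=\omega_j\eta_j$ with $r$-th roots of unity $\zeta_i,\omega_j$. Then $\Phi$ maps the matrix $(\zeta_iw_{ij})=(\omega_j^{-1}w'_{ij})$ to $(u(w),u'(w'))$.

(2) Let $x$ denote the coordinates of $\C^n$. As a module over $\C\{w_{11}^r,\dots,w_{22}^r,x\}$, the ideal $\fw^{2r}$ is generated by finitely many monomials in $w$ with at least $2r$ factors. Its $H$-invariant part is generated by those with $kr$ factors, where $k\ge2$. With $w_{ij}=\xi_i\eta_j$, such a monomial is
\[
\xi_1^{kr-a}\xi_2^{a}\,\eta_1^{kr-c}\eta_2^{c},\qquad 0\le a,c\le kr .
\]
Write $a=a_1+\dots+a_k$ and $c=c_1+\dots+c_k$ with integers $0\le a_l,c_l\le r$, such that $a_l\in\{0,r\}$ for $l\ne1$ and $c_l\in\{0,r\}$ for $l\ne2$. Then each factor $\xi_1^{r-a_l}\xi_2^{a_l}\eta_1^{r-c_l}\eta_2^{c_l}$ is a component of $u$ or of $u'$.
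\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cyclic}]
By Proposition~\ref{p:elim} there is a model $\Y\subset Q\times\C^n$ for which $H$ acts trivially on $\C^n$. Let $X\subset U\times\C^n$ be its image under $\Phi\times\mathrm{id}$. The ring $\cO_X$ is an analytic subalgebra of $\cO_\Y^H$ containing the coordinates of $\C^n$. By (M2), $X$ is $G'$-equivariantly isomorphic to $Y/H$.

By Lemma~\ref{l:deep}~(1), $\Y=\V(\theta_0,f_1,\dots,f_n)$ with $\theta_0\in\fw$. We apply Lemma~\ref{l:exch} with
\[
\fc=(w_{11}^r,w_{12}^r,w_{21}^r,w_{22}^r)\,\fw^{2r},\qquad \bar f_j=f_j|_{w=0}.
\]
By Lemma~\ref{l:U}~(2), the resulting invariant equations $\theta,f_1',\dots,f_n'$ lie in $\cO_{U\times\C^n}$, so they define $X$ in $U\times\C^n$. Moreover, since $\theta\in\fc$, we have
\begin{equation}\label{eq:theta}
\theta=\sum W_{ij}\,p_{ij}
\end{equation}
with invariant functions $p_{ij}\in\cO_{U\times\C^n}$ vanishing at the origin. Extend the $f_j'$ and the $p_{ij}$ to invariant functions on $\C^{4r+4}\times\C^n$, and extend $\theta$ by the formula \eqref{eq:theta}.

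On $\Sigma\times\Sigma\times\C^n$ consider the four equations
\begin{equation}\label{eq:four}
W'=W+\theta\begin{pmatrix}p_{22}&-p_{21}\\-p_{12}&p_{11}\end{pmatrix}.
\end{equation}
Taking determinants and using \eqref{eq:det} and \eqref{eq:theta}, we find that
\[
\theta^2\,(1+p_{11}p_{22}-p_{12}p_{21})=0
\]
at every solution. The second factor is a unit. Hence \eqref{eq:four} is equivalent to the five equations $W=W'$ and $\theta=0$.

By Lemma~\ref{l:U}~(1), $X$ is thus defined in $\Sigma\times\Sigma\times\C^n$ by \eqref{eq:four} and $f_1',\dots,f_n'$. Together with Lemma~\ref{l:scroll}, this gives
\[
2(2r-1)+4+n=(4r+4+n)-2
\]
invariant equations for $X$ in $\C^{4r+4+n}$.
\end{proof}

\section{The main results}\label{s:main}

We first remove Condition~\ref{c:square} for free actions, by passing to a double cover. Theorem~\ref{t:A} is a special case of the following.

\begin{thm}\label{t:quotient}
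Let $G$ be a finite abelian group and $Y$ a $G$-admissible surface germ. If $G$ acts freely on $Y\setminus\{o\}$, then $Y/G$ is a stable set-theoretic complete intersection.
\end{thm}

\begin{proof}
We use induction on $e=|G|$, the case $e=1$ being trivial. Write $G=H\times G'$ with $H$ cyclic of order $r\ge2$, and choose $\chi$ as in Section~\ref{s:models}. The group $G'$ acts freely on $(Y/H)\setminus\{o\}$, so it suffices to show that $Y/H$ is $G'$-admissible.

Embed $Y$ equivariantly in $\C^n$. At a point with trivial stabilizer, the degrees of the nonvanishing coordinates generate $\hat G$. Hence the monomials of degree $\chi$ with all exponents less than $e$ have no common zero on $Y\setminus\{o\}$. As $\dim Y=2$, two general linear combinations $y_1,y_2$ of these monomials have the same property. Let
\[
\tilde Y=\{t^2=y_1^{r-1}y_2\}\subset Y\times\C .
\]
Let $G$ act trivially on $t$, and let $\mu_2=\{\pm1\}$ act by $t\mapsto\pm t$. The equation is invariant, so $\tilde Y$ is $(G\times\mu_2)$-admissible. We also have $\tilde Y/\mu_2=Y$.

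The functions
\[
s_1=y_1^{r+1},\qquad s_2=y_2,\qquad s=y_1t
\]
on $\tilde Y$ satisfy Condition~\ref{c:square} for the factor $H$ of $G\times\mu_2$. By Theorem~\ref{t:cyclic}, $\tilde Y/H$ is $(\mu_2\times G')$-admissible. On $\tilde Y/H$, the functions $s_1=t$ and $s_2=s=0$ satisfy Condition~\ref{c:square} for the factor $\mu_2$. A second application of Theorem~\ref{t:cyclic} shows that $(\tilde Y/H)/\mu_2=Y/H$ is $G'$-admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
In each case the link $L$ of $X$ is a $\mathbb Q$-homology sphere. The universal abelian cover $Y$ of $X$ is then a normal surface singularity on which the finite abelian group $G=H_1(L,\mathbb Z)$ acts, freely off the origin, with quotient $X$. The germ $Y$ is a complete intersection
\begin{enumerate}
\item if $X$ is rational or minimally elliptic, by Okuma \cite[Theorem 1.2]{Ok};
\item if $X$ is quasihomogeneous, by Neumann \cite{Ne};
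\item if $X$ is a splice-quotient singularity, by Neumann and Wahl \cite[Theorem 7.2]{NW}.
\end{enumerate}
Now apply Theorem~\ref{t:quotient}.
\end{proof}

\begin{rem}
Theorem~\ref{t:A} is false in dimension three, because the link of $\C^3/\{\pm1\}$ is not simply connected. Our proof uses $\dim Y=2$ through (M1): a model has $n+1$ equations on the $n$-dimensional space $\{w=0\}$, so Lemma~\ref{l:kron} applies.
\end{rem}

In the rest of this section we consider minimal embeddings. Let $\pi\colon M\to X$ be a good resolution, not necessarily minimal, of a normal surface singularity. Let $A=\bigcup A_i$ be the exceptional set and $Z=\sum z_iA_i$ the fundamental cycle. We use the following standard facts (\cite{Ar}, \cite{Li}). The singularity is rational if and only if $p_a(Z)=0$. In that case $\fm_X\cO_M=\cO_M(-Z)$, the embedding dimension is $1-Z^2$, and a divisor having degree zero on every $A_i$ is principal near $A$. We put
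\[
\kappa(M)=-\sum_{z_i\ge2}z_i\,Z\cdot A_i .
\]
If $Z$ is reduced, then $\kappa(M)=0$. Thus Theorem~\ref{t:C} follows from the next result.

\begin{thm}\label{t:minimal}
If $X$ is rational and $\kappa(M)\le2$, then $X$ is a set-theoretic complete intersection in its minimal embedding, and hence in every embedding.
\end{thm}

\begin{proof}
We use induction on $m=-Z^2$. If $m\le2$, then $X$ is smooth or a hypersurface. Suppose that $m\ge3$. Since $m>\kappa(M)$, there is a component $A_1$ with $z_1=1$ and $Z\cdot A_1<0$. By plumbing, we embed a neighborhood of $A$ in a surface $M'$ containing a $(-1)$-curve $A_0$ which meets $A$ transversally at one general point $P\in A_1$ and nowhere else.

Let $Z'=Z+A_0$. Then $Z'\cdot A_0=0$ and $Z'\cdot A_1=Z\cdot A_1+1\le0$, while the other intersection numbers are those of $Z$. Also $(Z')^2=1-m<0$. Hence $A\cup A_0$ is negative definite \cite[Proposition 2]{Ar}, and by \cite{Gr} it has a contraction $\pi'\colon M'\to X'$. The fundamental cycle on $M'$ contains $A_0$, and its part supported on $A$ is nonzero and anti-nef on $A$. It is therefore at least $Z'$, and so equals $Z'$. Since $p_a(Z')=0$, the singularity $X'$ is rational of embedding dimension $m$, and $\kappa(M')=\kappa(M)$. By induction, $X'\subset\C^m$ is defined by $m-2$ equations.

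Take disjoint curve germs $D_0,D_\infty$ meeting $A_0$ transversally at points other than $P$. The divisor $D_0-D_\infty$ is principal. Subtracting a constant from a function with this divisor, we obtain a holomorphic map $\tau\colon M'\to\mathbb P^1$ with polar divisor $D_\infty$, which vanishes on $A$ and maps $A_0$ isomorphically onto $\mathbb P^1$. Both $\tau$ and the coordinates $x_1,\dots,x_m$ of $X'$ define elements of $\fm_X$.

We claim that these elements generate $\fm_X$. The $x_i$ give an exact sequence
\[
0\to\mathcal K\to\cO_{M'}^{\,m}\to\cO_{M'}(-Z')\to0 .
\]
Since they generate $\pi'_*\cO_{M'}(-Z')$ and $R^1\pi'_*\cO_{M'}=0$, we have $R^1\pi'_*\mathcal K=0$. The fibers of $\pi'$ have dimension at most one, so $H^1(\mathcal K\otimes\cO_{kA})=0$ for all $k\ge1$. By the theorem on formal functions, $R^1\pi_*(\mathcal K|_M)=0$. Therefore the $x_i$ generate the ideal $J\subset\cO_X$ of sections of $\cO_{M'}(-Z')$ near $A$. This is the ideal of functions vanishing on the germ $(A_0,P)$. Thus $\cO_X/J$ embeds in $\cO_{A_0,P}=\C\{\tau\}$, and hence equals it. The claim follows, and $(x_1,\dots,x_m,\tau)$ embeds $X$ in $X'\times\C\subset\C^{m+1}$.

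Finally, there are $d>0$ and $h\in\fm_{X'}$ such that the divisor of $h$ on $M'$ is $dD_\infty$ plus an exceptional cycle. The functions $h\tau^j$, $0\le j\le d$, belong to $\fm_{X'}$. So
\[
F=h\,(t-\tau)^d\in\cO_{X'}[t].
\]
The zero set of $F$ is the graph of $\tau$ over $X'\setminus\pi'(D_\infty)$. It is empty over $\pi'(D_\infty)\setminus\{o\}$, and it is the whole line over $o$. Hence it is the image of the proper map $(\pi',\tau)\colon M'\setminus D_\infty\to X'\times\C$. The fiber of this map over the origin is $A$, so the germ of $\V(F)$ at the origin is $X$. Thus $X\subset\C^{m+1}$ is defined by $m-1$ equations.
\end{proof}

\begin{rem}
A $(-3)$-curve meeting four disjoint $(-2)$-curves is the exceptional set of a rational singularity of multiplicity four with $\kappa(M)=4$. Theorem~\ref{t:B} applies to it, but we do not know whether three equations define it in $\C^5$.
\end{rem}

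\end{document}
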